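\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Bifurcation set in all fibre dimensions]{The bifurcation set of polynomial maps with fibres of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

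\begin{abstract}
The regular bifurcation values of polynomial maps $\C^m\to\C^k$ have been characterized when the fibres are curves, that is, for $m=k+1$. We characterize them for all $m>k$, with no hypothesis on the singularities at infinity. The criterion asks for a constant Euler characteristic and for no vanishing at infinity below the middle dimension. When the fibres are surfaces, and only then, one must also ask for a constant fundamental group at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:X\to Y$ be a morphism of nonsingular complex affine varieties, with fibres $F_t=f^{-1}(t)$. Its bifurcation set $B(f)$ consists of the points of $Y$ near which $f$ is not a trivial $C^\infty$ fibration. It contains $\overline{f(\Sing f)}$, and the problem is to recognize its other points.

For $f:\C^2\to\C$ these are the jumps of the Euler characteristic of the fibres, by Suzuki \cite{Su} and H\`a and L\^e \cite{HL}. The same test works for functions with isolated singularities at infinity \cite{Pa,ST}. Joi\c ta and Tib\u ar \cite{JT1} settled the case of all maps whose fibres are curves, where one must also exclude components which vanish at infinity. In higher dimension they showed that even connected, mutually diffeomorphic fibres may hide a bifurcation value \cite{JT2}, which answers a question of Gurjar. Ishikawa and Nguyen \cite{IN} have characterized the weaker property of being a Serre fibration.

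Our aim is a criterion valid in every fibre dimension. An example (\S\ref{s:example}) shows that for families of surfaces the homotopy type of the fibres is not enough. The complete answer is as follows.

\begin{theorem}\label{t:main}
Let $f:X\to Y$ be a morphism of nonsingular connected affine varieties with $d=\dim X-\dim Y\ge1$, and let $\lambda\in\im f\setminus\overline{f(\Sing f)}$. Then $\lambda\notin B(f)$ if and only if:
\begin{enumerate}
\item[(a)] $\chi(F_t)$ is constant near $\lambda$;
\item[(b)] there is no vanishing at infinity in dimensions $<d$ at $\lambda$ (Definition \ref{d:nv});
\item[(c)] in case $d=2$, corresponding components of $F_t$ and $F_\lambda$ have isomorphic fundamental groups at infinity, for $t$ near $\lambda$.
\end{enumerate}
\end{theorem}

For $d=1$ this is \cite[Theorem 1.1]{JT1}. We deduce it from a statement about the cobordism $\overline W_t$ which joins, inside $F_t$, the link at infinity of $F_\lambda$ to that of $F_t$.

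\begin{theorem}\label{t:hcob}
Let $f$ and $\lambda$ be as above. If $\overline W_t$ is an $h$-cobordism for all $t$ near $\lambda$, then $\lambda\notin B(f)$.
\end{theorem}

For $d\ge3$ the proof uses high-dimensional topology, in the manner of L\^e and Ramanujam \cite{LR}. Most of the paper concerns $d=2$, where $\overline W_t$ is a $4$-manifold and no smooth $h$-cobordism theorem is available. There we single out the \emph{ordinary} affine surfaces (Definition \ref{d:types}), which include all those of logarithmic Kodaira dimension $\bar\kappa\ge0$. For them condition (b) can be dropped.

\begin{theorem}\label{t:ord}
Let $f$ and $\lambda$ be as above, with $d=2$ and $F_\lambda$ ordinary. If the fibres near $\lambda$ are connected and have the same Euler characteristic and isomorphic fundamental groups at infinity, then $\lambda\notin B(f)$.
\end{theorem}

The count of Euler characteristics in Step 2 of its proof, based on the Bogomolov--Miyaoka--Yau inequality, is the one used in the recent preprint \cite{OA} on the local $\mu$-constant problem for surfaces. In the local problem the minimal model program is relative to the given family and leaves its smooth part untouched. At infinity it would remove affine lines from the special fibre, or contract that fibre, so we use a non-projective variant. The surfaces which are not ordinary need other arguments, given in \S\ref{s:special}. For families of affine planes a stronger, algebraic, triviality is known by Sathaye's theorem \cite{Sa}.

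\section{Vanishing below the middle dimension and an example}

A \emph{core} of a manifold $F$ is a compact submanifold $M$ of codimension zero such that $F\setminus\Int M$ is diffeomorphic to $\partial M\times[0,\infty)$. The region between two nested cores is an $h$-cobordism. By Ehresmann's theorem, a core $M$ of $F_\lambda$ is transported to submanifolds $M_t\subset F_t$ for $t$ near $\lambda$, uniquely up to isotopy.

Embed $X$ in some $\C^N$. Unless stated otherwise, $M=F_\lambda\cap\{\|x\|\le R\}$ for a fixed large $R$. Its boundary is the \emph{link at infinity} of $F_\lambda$, and $\pi_1(\partial M)$ is the \emph{fundamental group at infinity}. For $t$ near $\lambda$ put
\[
M_t=F_t\cap\{\|x\|\le R\},\quad W_t=F_t\setminus\Int M_t,\quad \overline W_t=W_t\cap\{\|x\|\le R_t\},
\]
where $R_t$ exceeds $R$ and all critical values of $\|x\|$ on $F_t$.

\begin{definition}\label{d:nv}
There is \emph{no vanishing at infinity in dimensions $<d$} at $\lambda$ if the pair $(W_t,\partial W_t)$ is $(d-1)$-connected for all $t$ near $\lambda$. This means that every map $(D^i,S^{i-1})\to(W_t,\partial W_t)$ with $0\le i<d$ can be deformed into $\partial W_t$, relative to $S^{i-1}$.
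\end{definition}

The condition does not depend on the core. For $d=1$ it says that each component of $F_t$ meets $M_t$, which is the property (NV) of \cite{JT1}. For $d\ge2$ it gives a bijection between the components of $F_\lambda$ and those of $F_t$, which is the one meant in (c).

Condition (a) cannot be omitted from Theorem \ref{t:main}, as $x+x^2y$ shows. Neither can (b), by \cite{JT1,JT2}. The next example deals with (c).

\subsection{Main example}\label{s:example}
Let $g=\bigl((xz+1)^3-(yz+1)^2\bigr)/z$. The surface $\{g=1\}\subset\C^3$ is smooth, contractible and not isomorphic to $\C^2$ \cite{tDP}. It is therefore not simply connected at infinity \cite{Ra}. Since $g(cx,cy,z/c)=c\,g(x,y,z)$, all nonzero values of $g$ are regular and have isomorphic fibres. With $p=(1,1,0)\in\{g=1\}$, define the polynomial map
\[
f:\C^3\times\C\to\C^2,\qquad f(v,s)=\Bigl(\frac{g(p+sv)-1}{s},\,s\Bigr).
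\]
It is a submersion over a neighbourhood of the origin. The fibre over $(b,0)$ is a plane, and for $s\neq0$ the fibre over $(b,s)$ is isomorphic to $\{g=1+sb\}$. So all these fibres are contractible, $M_t$ is a ball, and $W_t$ is simply connected. Conditions (a) and (b) hold at the origin, and yet it is a bifurcation value.

\section{Preliminary results}

We first show that local triviality can be tested one fibre at a time. The method is the engulfing used by Meigniez \cite{Me} for fibres $\mathbb R^p$.

\begin{proposition}\label{p:core}
Let $p$ be a $C^\infty$ submersion with fibres $F_t$, and $M$ a core of $F_\lambda$. Then $p$ is $C^\infty$ trivial near $\lambda$ if and only if $M_t$ is a core of $F_t$ for all $t$ near $\lambda$.
\end{proposition}

\begin{proof}
Necessity follows from isotopy extension. Conversely, let $U=M\cup(\partial M\times[0,\infty))\cong F_\lambda$ be a thin neighbourhood of $M$, and $U_r=M\cup(\partial M\times[0,r))$. Choose a small closed cube $I$ around $\lambda$, of real dimension $n$, and a fibre-preserving open embedding $U\times I\subset p^{-1}(I)$. Each $\overline U_r\times\{t\}$ is a core of $F_t$.

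We claim that for every $r$ and every compact $C_0\subset p^{-1}(I)$, some fibre-preserving diffeomorphism of $p^{-1}(I)$ fixes $U_r\times I$ and maps $C_0$ into $U_{r+1}\times I$.

For each $t$, the collar of $F_t$ gives a compactly supported vector field which vanishes on $U_r$, points inward along $\partial U_{r+1}$, and whose flow brings $C_0\cap F_t$ into $U_{r+1}$. It extends to a vertical field with the same properties on the nearby fibres. Cut $I$ by finitely many coordinate hyperplanes into boxes over which such fields exist. Multiply each field by a function on $I$ which is positive on its box, except on the cutting hyperplanes, and zero elsewhere. Let $\xi_0$ be the sum. Its flow maps $U_{r+1}\times I$ into itself and keeps $C_0$ in a compact set $C_1$. Over the complement of the hyperplanes it brings $C_0$ into $U_{r+1}\times I$.

Repeat with $C_1$ and new hyperplanes, and so on, to get $\xi_0,\dots,\xi_n$. A point of $I$ has $n$ coordinates, so it avoids the hyperplanes of at least one of the $n+1$ stages. Hence $I$ is a union of compact sets $I_j$, with $I_j$ disjoint from the hyperplanes of stage $j$. The composite of the flows of $\xi_0,\dots,\xi_n$, for large times, proves the claim.

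Now exhaust $p^{-1}(I)$ by compact sets $C^r$. Choose successively diffeomorphisms $g_r$ fixing $U_r\times I$ such that $g_r\cdots g_1(C^r)\subset U_{r+1}\times I$. These composites stabilize on compact sets to a fibre-preserving diffeomorphism $p^{-1}(I)\to U\times I$.
\end{proof}

\begin{lemma}\label{l:curve}
Let $f,\lambda$ be as in Theorem \ref{t:main}. If the pull-back of $f$ by every germ of smooth algebraic curve $(\Delta,0)\to(Y,\lambda)$ is trivial after a finite base change, then $\lambda\notin B(f)$.
\end{lemma}

\begin{proof}
Otherwise there are $t_i\to\lambda$ such that $M_{t_i}$ is not a core. There is a finite algebraic stratification of $Y$ with $f$ locally trivial over each stratum, and we may assume that the $t_i$ lie in one stratum $Z$. By isotopy extension, the diffeomorphism type of $(F_t,M_t)$ is locally constant on $Z$. A subsequence of $(t_i)$ converges to a point $z$ of the normalization of $\overline Z$. Arbitrarily small neighbourhoods of $z$ meet $Z$ in connected sets, and over these no $M_t$ is a core. A curve through $z$ meeting $Z$ now contradicts Proposition \ref{p:core}.
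\end{proof}

\begin{proposition}\label{p:homotopy}
If $f$ is topologically trivial near $\lambda$, then \textup{(a), (b), (c)} hold. If they hold, then $\overline W_t$ is an $h$-cobordism for $t$ near $\lambda$.
\end{proposition}

\begin{proof}
Let $\Phi_t:F_\lambda\to F_t$ be a trivialization with $\Phi_\lambda=\mathrm{id}$. Only (b) needs proof. Put $W^r_t=F_t\cap\{\|x\|\ge r\}$. For $t$ near $\lambda$ we have
\[
\Phi_t(W_\lambda^{R+3})\subset W_t^{R+2}\subset\Phi_t(W_\lambda^{R+1})\subset W_t^R .
\]
Any two consecutive inclusions compose to a homotopy equivalence, so all three are homotopy equivalences. The map $\Phi_t^{-1}:\partial W_t^{R+2}\to W_\lambda^{R+1}$ is close to the transport onto $\partial W_\lambda^{R+2}$, so it is one too. Hence so is $\partial W_t^{R+2}\subset W_t^{R+2}$, and (b) follows.

Now assume (a), (b), (c), and write $\partial\overline W_t=N\sqcup N'$ with $N=\partial M_t$. By (a), $\chi(\overline W_t,N)=0$. If $d=1$, each component of $\overline W_t$ meets $N$ by (b), and meets $N'$ by the maximum principle. So all components are annuli.

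Let $d\ge2$. By Andreotti--Frankel, $\overline W_t$ is built on $N$ with handles of index $\le d$. By (b), $H_*(\overline W_t,N)$ is free and concentrated in degree $d$, hence zero. We may now take $\overline W_t$ connected, with group $\pi$.

The map $\pi_1(N)\to\pi$ is bijective. For $d\ge3$ this is contained in (b). For $d=2$ the map is onto by (b). Moreover $\pi$ is obtained from the residually finite group $\pi_1(N)$ \cite{He} by adding generators and relations with a unimodular exponent matrix, so the map is injective by \cite{GR}, as in \cite{Go}.

The relative homology of the universal covers is then concentrated in degree $d$, where it is a stably free $\Z\pi$-module of rank zero. It vanishes because $\Z\pi$ is stably finite (Kaplansky). So $N\subset\overline W_t$ is a homotopy equivalence.

Seen from $N'$, the handles have index $\ge d$. Thus $\pi_1(N')\to\pi$ is bijective for $d\ge3$ and onto for $d=2$. In the latter case $\pi_1(N')\cong\pi$ by (c). Finitely generated residually finite groups are Hopfian, so the map is again bijective. Poincar\'e duality shows that $N'\subset\overline W_t$ is a homotopy equivalence.
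\end{proof}

Thus Theorem \ref{t:main} follows from Theorem \ref{t:hcob}.

We turn to a smooth connected affine surface $F$, using the terminology of \cite{KM2}. A \emph{completion} of $F$ is a normal projective surface $S$ with a reduced divisor $D$ such that $F=S\setminus D$. We write $L=K_S+D$.

\begin{definition}\label{d:types}
The surface $F$ is of \emph{type A} if it has a morphism onto an affine curve with general fibre $\C$. It is of \emph{type P} if it has a dlt completion in which $D\cong\bP^1$ carries exactly three singular points and $L\cdot D<0$. It is \emph{ordinary} if it is of neither type.
\end{definition}

Both types have $\bar\kappa=-\infty$. In type P the link at infinity is $S^3/G$, for a finite non-abelian group $G\subset U(2)$ acting freely.

\begin{lemma}\label{l:surf}
\textup{(1)} In a dlt completion of an ordinary surface, the components of $D$ on which $L$ is negative have a negative definite intersection matrix. An ordinary surface has a dlt completion with $L$ nef on $D$.

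\textup{(2)} If $F$ has an lc completion with $L$ nef on $D$, then its link at infinity is aspherical, and the number $\theta(F)=L\cdot D$ depends only on the fundamental group at infinity.
\end{lemma}

\begin{proof}
(1) Suppose that a component $C$ has $L\cdot C<0\le C^2$. By adjunction $C\cong\bP^1$ and $\nu+\sum(1-1/r_i)<2$, where $\nu$ counts the nodes of $D$ on $C$ and the $r_i$ are the orders of the singular points on $C$. As $F$ is not of type P, there is $q\in C$ such that $C\setminus\{q\}$ contains no node and at most one singular point. If $C^2>0$, a toric blow-up at $q$ makes $C^2=0$, and still $L\cdot C<0$ for the new reduced boundary. By Riemann--Roch, $C$ then supports a fibre of a ruling, whose general fibre meets $D$ once. So $F$ is of type A, a contradiction.

Hence every $L$-negative component can be contracted. The result is a dlt completion in which the other ones are still $L$-negative. Both assertions follow by induction.

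(2) A crepant modification makes the completion dlt without changing $L\cdot D$. The tori around the nodes of $D$ cut the link into Seifert manifolds, one for each component $C$, with base orbifold of Euler characteristic $-L\cdot C\le0$. So the tori are incompressible and the link is aspherical. A subfamily of them is the JSJ family. Erasing the others does not change the sum of the orbifold Euler characteristics, since a piece with negative characteristic has only one Seifert fibration. So $\theta$ depends only on the link, which is determined by its fundamental group (Waldhausen, Scott).
\end{proof}

In the next two sections $\cX\to\Delta$ is a smooth affine algebraic family of connected surfaces $X_t$, restricted to a small disc around a point $0$ of a smooth curve. By Lemma \ref{l:curve} it is enough to treat such families, and we may shrink $\Delta$ and make finite base changes. By semistable reduction, $\cX$ lies in a smooth threefold $\cV$, projective over $\Delta$, such that
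\begin{equation}\label{eq:ss}
V_0=S+E,\qquad \cX=\cV\setminus(\cD\cup E).
\end{equation}
Here $S$ is the closure of $X_0$, $E=\sum E_i$, $\cD$ is horizontal, and $\cD+V_0$ is a reduced simple normal crossing divisor.

\section{Proof of Theorem \ref{t:ord}}

We shall contract $E$ without touching $\cX$, and then show that the resulting compactification is equisingular. Put $L=K_{\cV}+\cD+V_0$.

\medskip\noindent\textbf{Step 1.}
We set up a minimal model program in which only $E$ is required to stay projective. A \emph{model} is a normal complex threefold $\cV$, proper over $\Delta$, obtained from \eqref{eq:ss} by a bimeromorphic map which extracts no divisor, such that the strict transforms satisfy:
\begin{enumerate}
\item[(i)] $K_{\cV}$ and all components of $\cD+V_0$ are $\Q$-Cartier, $(\cV,\cD+V_0)$ is lc, and $(\cV,\cD+E)$ is dlt;
\item[(ii)] $E$ is projective;
\item[(iii)] $\cX':=\cV\setminus(\cD\cup E)$ is the complement in $\cX$ of a hypersurface disjoint from $X_0$, and $\chi(X'_t)<\chi(X_t)$ for $t\ne0$ unless $\cX'=\cX$.
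\end{enumerate}
We call the model \emph{dlt} if $(\cV,\cD+V_0)$ is dlt.

In any model $\cV$ is klt, so $S$ and $E$ are Cohen--Macaulay. The surface $S$ is smooth along $X_0$. It is also smooth at the general points of its boundary, where it meets another component of an lc boundary. So $S$ is an lc completion of $X_0$ with quotient singularities. We have $L|_S=K_S+\Gamma+D'$, where $\Gamma=S\cap E$ and $D'=\cD|_S$ are reduced.

Consider the following choices of a boundary $\Theta$ and of a set $\mathcal R$ of $(K_{\cV}+\Theta)$-negative curves.
\begin{enumerate}
\item[(I)] $\cV$ is dlt, $\Theta=\cD+V_0$, and $\mathcal R$ is an $L$-negative extremal ray of $\NE(E)$.
\item[(II)] $\cV$ is dlt, $\Theta=\cD+V_0$, and $\mathcal R$ is one $L$-negative component of $D'$.
\item[(III)] $\Theta=\cD+E$, and $\mathcal R$ is an extremal ray of $\NE(E)$ with $L\cdot\mathcal R=0<S\cdot\mathcal R$.
\end{enumerate}

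\begin{lemma}\label{l:step}
In each case there is a projective bimeromorphic contraction $\phi:\cV\to\mathcal Z$ over $\Delta$ which contracts in $V_0$ exactly the curves of $\mathcal R$. The log canonical model $(\cV^+,\Theta^+)$ of $(\cV,\Theta)$ over $\mathcal Z$ exists and is a dlt pair, and $\cV^+$ is a model. There is no infinite sequence of steps of kinds \textup{(I), (II)}, and none of kind \textup{(III)}.
\end{lemma}

\begin{proof}
By adjunction, $(K_{\cV}+\Theta)|_E$ is the log canonical class of a projective semi log canonical pair. The contraction and vanishing theorems for such pairs \cite{Fu2} give a contraction $\phi_E:E\to E'$ of $\mathcal R$, with $E'$ projective and $R^1\phi_{E*}\cO_E=0$. In case (II) let $\phi_E$ be the identity.

The curves of $\mathcal R$ lying in $S$ have a negative definite intersection matrix there. In cases (I) and (II) this is Lemma \ref{l:surf}(1). In case (III) they are components of the effective divisor $E|_S$, and it is negative on them. Let $\phi_S:S\to S'$ contract them. For small $\varepsilon>0$ write
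\[
-\Gamma\sim_\Q K_S+(1-\varepsilon)D'+(\varepsilon D'-L).
\]
The last term is $\phi_S$-nef, so $R^1\phi_{S*}\cO_S(-\Gamma)=0$ by Kawamata--Viehweg vanishing. In particular $\Gamma'=\phi_S(\Gamma)$ has $\cO_{\Gamma'}=\phi_{S*}\cO_\Gamma$, and $\phi_E$ induces a finite map $\Gamma'\to E'$.

Gluing $S'$ to $E'$ along this map gives a compact complex space $Z_0$ and a morphism $\phi_0:V_0\to Z_0$. The sequence
\[
0\to\cO_S(-\Gamma)\to\cO_{V_0}\to\cO_E\to0
\]
shows that $\phi_{0*}\cO_{V_0}=\cO_{Z_0}$ and $R^1\phi_{0*}\cO_{V_0}=0$. A morphism of compact complex spaces with these two properties extends to every flat deformation of its source \cite[(11.4)]{KM1}. This gives $\phi$. It is an isomorphism near $X_0$, and $-(K_{\cV}+\Theta)$ is $\phi$-ample.

The contracted curves are numerically proportional. By the relative base point free theorem, each $\Q$-Cartier divisor on $\cV$ is, locally over $\mathcal Z$, $\Q$-linearly equivalent to a multiple of $K_{\cV}+\Theta$. So $\cV^+$ is also the canonical model of the klt pair $(\cV,(1-\varepsilon)\Theta)$. It exists because canonical algebras of klt pairs are locally finitely generated for projective morphisms of complex spaces \cite{DHP,Fu3}. The same equivalence shows that $\Q$-Cartier divisors remain $\Q$-Cartier. Discrepancies of $(\cV,\Theta)$ increase strictly over the exceptional locus, so $(\cV^+,\Theta^+)$ is dlt. In case (III), $L$ and $L^+$ are pulled back from $\mathcal Z$, so $(\cV^+,\cD^++V_0^+)$ is lc. Finally $E^+$ is projective over $E'$. This proves (i) and (ii).

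For $t\ne0$, a nontrivial fibre of $\phi$ in $V_t$ is a tree of smooth rational curves. It meets $\cD$ in a connected set, by the connectedness lemma \cite[5.48]{KM2}. Each of its components meets $\cD$, because $X_t$ is affine. So it meets $X'_t$ in a disjoint union of affine lines, and removing these lowers $\chi$. The set $\cX'\setminus\mathrm{Exc}(\phi)$ is the complement of a hypersurface in $\cX$, hence is Stein. Its complement in $\cV^+$ therefore has pure codimension one, and equals $\cD^+\cup E^+$. This proves (iii).

A step which contracts a divisor lowers $b_2(V_t)$ or the number of components of $E$. The other steps are flips of the dlt pair $(\cV,\Theta)$ along curves lying in compact components of $\Theta$. Such flips terminate by Shokurov's special termination. Its proof \cite{Fu1} uses only the negativity lemma and adjunction to these components and their strata, which are projective, so it applies here.
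\end{proof}

\medskip\noindent\textbf{Step 2.}
Perform steps (I) and (II) as long as possible. We reach a dlt model with $L$ nef on $V_0\setminus X_0$.

For $y\in V_0$ let $\alpha(y)$ be the Euler characteristic of the intersection of $X'_t$ with a small ball around $y$, for $0<|t|\ll1$. Then $\chi(X'_t)=\int_{V_0}\alpha\,d\chi$, and $\alpha=1$ on $X_0$.

Suppose that $y$ lies on at least two components of $\cD+V_0$. Take a finite cover of the germ $(\cV,y)$, unramified over the smooth locus, on which they become Cartier. The pair upstairs is dlt, so two of these divisors cut out a smooth curve, and the pair has simple normal crossings. The piece of $X'_t$ at $y$ thus has a finite cover homotopy equivalent to a torus of positive dimension. Hence $\alpha(y)=0$.

Let $E_i^\circ$ be the complement in $E_i$ of the other components of $\cD+V_0$. At $y\in E_i^\circ$, the piece is the Milnor fibre of a smoothing of a normal surface germ. It has $b_1=0$ \cite{GS}. So $\alpha(y)\ge1$, with equality outside a finite set.

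By adjunction, $L|_{E_i}$ is the nef log canonical class of the dlt pair $(E_i,E_i\setminus E_i^\circ)$. There is no fractional different, since $E_i$ is normal, and Cartier along $E_i^\circ$. The logarithmic Bogomolov--Miyaoka--Yau inequality \cite{La} bounds $L^2\cdot E_i$ by three times the orbifold Euler characteristic of $E_i^\circ$, hence by $3\chi(E_i^\circ)$. Since $\chi(X_t)=\chi(X_0)$, we obtain
\[
0\ \ge\ \chi(X'_t)-\chi(X_0)\ \ge\ \sum_i\chi(E_i^\circ)\ \ge\ \frac13\sum_iL^2\cdot E_i\ \ge\ 0 .
\]
Consequently
\begin{equation}\label{eq:null}
\cX'=\cX,\qquad L\text{ is nef on }V_0\setminus X_0,\qquad L^2\cdot E_i=0\ \text{ for all }i.
\end{equation}

\medskip\noindent\textbf{Step 3.}
Now perform steps (III) as long as possible. They are crepant for $L$ and do not change $V_t$ for $t\ne0$, so \eqref{eq:null} is preserved. At the end,
\begin{equation}\label{eq:face}
S\le0\quad\text{on the face }\NE(E)\cap L^\perp .
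\end{equation}
We claim that then $E=0$.

The nef class $L|_{E_i}$ lies in this face. Hence $L\cdot S\cdot E_i=0$ for all $i$, that is, $L\cdot\Gamma=0$. The divisor $L$ is nef on the boundary of $S$, and by specialization on that of $V_t$. Lemma \ref{l:surf}(2) and the hypothesis give
\[
L\cdot\cD\cdot(S+E)=\theta(X_t)=\theta(X_0)=L\cdot\cD\cdot S .
\]
So $L\cdot E\cdot G=0$ for each component $G$ of $\cD$. The same holds for each component $G$ of $V_0$, since $E\sim-S$.

Let $H$ be the strict transform of a general hyperplane section of the initial projective model. Some nonzero regular function on $\cX$ vanishes on $H$. Its divisor is $H+H'+A$, where $A$ is supported on $\cD+V_0$, and $H'$ is effective and has no component there. Intersecting with $L\cdot E$ gives $L\cdot H\cdot E_i=0$ for all $i$. But $H\cap E_i$ contains a big divisor of $E_i$, namely the transform of a general very ample curve. So $L|_{E_i}$ is numerically trivial, and the face in \eqref{eq:face} is all of $\NE(E)$. If $E\ne0$, a general ample curve on a component meeting $S$ contradicts \eqref{eq:face}. The claim is proved.

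\medskip\noindent\textbf{Step 4.}
We now have $\cX=\cV\setminus\cD$ and $V_0=S$. Let $y\in\cD\cap S$. Pass to a finite Galois cover of $(\cV,y)$, unramified over the smooth locus, on which $K_{\cV}$ and $\cD$ are Cartier, say $\cD=\{z=0\}$. The cover is Cohen--Macaulay, so $(z,t)$ is a flat map. By adjunction its central fibre is a semi log canonical curve, hence smooth or nodal.

In the smooth case the pair is a product over $\Delta$, and $\alpha(y)=0$. In the nodal case, which occurs at finitely many $y$, the cover is $\{uv=g(z,t)\}$. Here $g(z,0)\not\equiv0$ because $X_0$ is smooth. Projection to $z$ shows that $\alpha(y)$, multiplied by the degree of the cover, is the number of small nonzero roots of $g(\cdot,t)$.

The sum of these $\alpha(y)$ is $\chi(X_t)-\chi(X_0)=0$. So $g$ is always a unit times a power of $z$, and the pair is a product in this case too.

Averaging over the Galois groups, we obtain near each $y$ a holomorphic lift of $\partial/\partial t$ tangent to $\cD$. Glue these lifts, and arbitrary ones on $\cX$, by a partition of unity. The derivatives of $\log|z|$ along the resulting fields are bounded, so their trajectories do not reach $\cD$ in finite time. Their flows trivialize $\cX$. Theorem \ref{t:ord} is proved. \qed

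\section{Proof of Theorem \ref{t:hcob}}\label{s:special}

If $d=1$, then $\overline W_t$ is a union of annuli. If $d\ge3$, we use the fact that an $h$-cobordism of dimension at least $6$, with one end removed, is diffeomorphic to a half-open collar on the other end, whatever its torsion \cite{St}. In both cases $M_t$ is a core, and Proposition \ref{p:core} applies.

Let $d=2$. We pull back to a curve, and after a base change the family splits into families $\cX\to\Delta$ with connected fibres. The inclusion $M_t\subset X_t$ is a homotopy equivalence. The links at infinity of $X_0$ and $X_t$ have the same group $\pi=\pi_1(W_t)$. By Theorem \ref{t:ord} we may assume that $X_0$ is of type A or P.

By the type of $X_t$ we mean that of the geometric generic fibre. After a base change, its completions and fibrations are defined for all $t\ne0$. Step 1 proves the theorem when $X_t$ is of type A. Step 2 shows that otherwise both $X_0$ and $X_t$ are of type P, and Step 3 treats that case.

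\medskip\noindent\textbf{Step 1.}
Suppose that there are surjections $\rho_t:X_t\to\Sigma_t$ onto smooth affine curves, with general fibre $\C$. Their fibres are disjoint unions of lines, possibly multiple. They are onto on $\pi_1$, and $b_1(X_t)=b_1(\Sigma_t)$. The Gysin sequence gives
\begin{equation}\label{eq:H2}
H^2(X_t;\Z)=\bigoplus_{b\in\Sigma_t}\Z^{\{\text{components of }\rho_t^{-1}(b)\}}\big/\,\Z\cdot\rho_t^*(b).
\end{equation}

\smallskip\noindent\emph{Extension to $t=0$.}
We claim that $\rho_t$ has a nonconstant limit $\rho_0:X_0\to\Sigma_0$, where $(\Sigma_t)_{t\in\Delta}$ is a smooth proper family of curves with disjoint sections removed.

If $\Sigma_t=\C$, subtract from $\rho$ its value along a section of $\cX$, and divide by a suitable power of $t$. If $\Sigma_t=\C^*$, multiply $\rho$ by a power of $t$ to make it a unit on $\cX$. Otherwise $\Sigma_t$ is hyperbolic. Since $\rho_t$ decreases the Kobayashi metric, $\pi_1(\Sigma_t)$ is generated by loops of bounded length based at any point of $\rho_t(M_t)$. By the collar lemma no closed geodesic of $\Sigma_t$ shrinks to a point, and $\rho_t(M_t)$ does not escape into a cusp. So the stable limit of $\Sigma_t$ is smooth, and $\rho$ extends. In the last two cases $\rho_0$ is onto on $\pi_1$. This proves the claim.

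There is a nonzero locally nilpotent derivation $\delta$ of $\cO(\cX)$ tangent to the fibres of $\rho$. Dividing by a power of $t$, we make it nonzero on $X_0$. So $\rho_0=g\circ w$, where $w:X_0\to\widetilde\Sigma$ is a surjection onto a smooth affine curve with general fibre $\C$, and $b_1(\widetilde\Sigma)=b_1(\Sigma_0)$. If this number is positive, $g$ is finite and unramified by Riemann--Hurwitz. Being onto on $\pi_1$, it is an isomorphism. Otherwise $g:\C\to\C$ is a polynomial. Let $e=\deg g$.

Fix a large core $\bD$ of $\Sigma_0$, and regard it as holomorphically embedded in all nearby $\Sigma_t$. Put $\Omega_t=\rho_t^{-1}(\bD)$. The components of the fibres over $\Sigma_t\setminus\Int\bD$ miss $M_t$, so they vanish in $H^2(X_t;\Z)$. By \eqref{eq:H2}, these fibres are reduced and irreducible. Thus $\rho_t$ is a $\C$-bundle there, and $\Omega_t\subset X_t$ is a homotopy equivalence.

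Let $h$ be a holomorphic function on $\Omega_t$ such that $(\rho_t,h)$ is proper. Call a point \emph{critical} if $dh=0$ there, or if it lies over $\partial\bD$ and $d|h|$ is a negative multiple of the outward conormal. We shall use the following fact, which is also valid for $t=0$:
\begin{equation}\label{eq:flow}
\begin{gathered}
\text{if }\{|h|\ge c\}\text{ contains no critical point, then }\Omega_t\cap\{|h|\le c\},\\
\text{with its corners rounded, is a core of }X_t.
\end{gathered}
\end{equation}
Indeed, there is then a vector field on $\{|h|\ge c\}$ which decreases $|h|$ and points inward over $\partial\bD$. Extend it over the annuli $\Sigma_t\setminus\bD$ as a complete lift of an inward field. Its trajectories give the collar.

\smallskip\noindent\emph{A proper function.}
Complete the fibres of $w$ and contract the vertical boundary curves. The singularities so created are rational, and the section at infinity is $\Q$-Cartier and relatively ample. A high multiple of it has a holomorphic section which does not vanish along that curve, and we may take it algebraic if $\widetilde\Sigma=\C$. This is a function $u_0$ on $X_0$, polynomial on the fibres of $w$, with $(\rho_0,u_0)$ proper. Extend it to a function $u$ on $\cX$, algebraic if $u_0$ is. Let $C_t\subset\Omega_t$ be the part of the divisor of $u$ which stays near $\{u_0=0\}$ as $t\to0$. The family $(C_t)$ is finite and flat over $\bD\times\Delta$.

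Let $\zeta$ be a regular function on $\cX$ of degree one on the general fibre of $\rho$. Let $\zeta_i(\rho,t)$ be its values at the points of $C_t$, and put $P=\prod_i(\zeta-\zeta_i)$. For $t\ne0$, the divisor of $P$ is the sum of $C_t$ and a vertical divisor. The curve $C_t$ is principal on a transported core of $X_0$, by \eqref{eq:flow} applied to $u_0$. So its class in $H^2(\Omega_t;\Z)$ is zero. By \eqref{eq:H2}, the vertical divisor is a combination of full fibres.

Dividing $P$ by a function of $(\rho,t)$, we get a holomorphic function $h$ with divisor $C_t$ on each $\Omega_t$, including $t=0$. If $\Sigma_t=\C$, we divide by a power of $t$ and by factors $\rho-b(t)$. Then $h$ does not depend on $\bD$, and is a polynomial in $\zeta$ whose coefficients are algebraic functions of $(\rho,t)$.

The map $(\rho_t,h)$ is proper. For $t\ne0$, the function $h$ has a pole on the section at infinity, and $C_t$ misses the boundary. The vertical boundary consists of negative definite trees attached to that section, so $h$ has a pole on each of their components. For $t=0$, note that $h$ is killed by a power of $\delta$. So it is polynomial on the general fibre of $w$, and the unit $h/u_0$ is a function of $w$.

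Fix a large $c_0$. By \eqref{eq:flow}, $\Omega_0\cap\{|h|\le c_0\}$ is a core of $X_0$. Its transport is the whole of $\Omega_t\cap\{|h|\le c_0\}$, since each component of that set meets $C_t$. We take these sets as $M$ and $M_t$. By \eqref{eq:flow} and Proposition \ref{p:core}, it remains to show that $h$ has no critical point outside $M_t$, for small $t\ne0$.

Write $\Omega(c)=\Omega_t\cap\{|h|\le c\}$. It is Runge in the Stein surface $\Omega_t$, so $H_3(X_t,\Omega(c);\F)=0$ for every field $\F$. Therefore
\begin{equation}\label{eq:runge}
H_2(\Omega(c),A;\F)=0\quad\text{if }A\subset\Omega(c)\text{ and }H_*(X_t,A;\Z)=0 .
\end{equation}

\smallskip\noindent\emph{Polar points.}
A \emph{polar point} is a point where the derivative of $h$ along the fibre of $\rho_t$ vanishes. Critical points over $\partial\bD$ are polar. Over a point of $\partial\bD$, the set $M_t$ consists of $e$ discs, which we call \emph{sheets}. A count of degrees leaves $e-1$ polar points outside the sheets, with multiplicities.

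Suppose $e>1$, so that $\Sigma_t=\C$. We take $\bD=\{|\rho|\le R\}$, and shall also use the radius $2R$. We locate the polar points as in the tree model of Kuo and Lu \cite{KL}. Expand the $\zeta_i$ as Puiseux series in $t$ whose coefficients are Puiseux series in $1/\rho$. Leading terms give their behaviour on $R\le|\rho|\le2R$, if first $R$ is large and then $t$ is small.

The monodromy around $\rho=\infty$ permutes the sheets cyclically, because $g$ is a polynomial. Group the sheets into nested clusters according to the orders of their mutual distances, the sheets being the clusters of level $0$. By transitivity, all clusters of level $j\ge1$ are conjugate, and each consists of $p_j\ge2$ clusters of level $j-1$. Rescale a cluster of level $j$ by an affine fibre coordinate $z$, so that its subclusters converge to distinct points. Its stabilizer is cyclic and permutes these points transitively by affine maps. So we may take them to be the $p_j$-th roots of unity. In this coordinate
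\begin{equation}\label{eq:cluster}
h=\gamma_j\,t^{-a_j}\rho^{k_j}\bigl((1-z^{p_j})^{m_j}+o(1)\bigr),\qquad\gamma_j\in\C^*,\quad a_j,k_j\in\Q .
\end{equation}
Here $a_j>0$, since the sheets are not joined at bounded values of $h$. The pairs $(a_j,k_j)$ increase strictly with $j$ in the lexicographic order.

Each cluster of level $j$ has $p_j-1$ polar points near $z=0$. Together these account for all the $e-1$ polar points outside the sheets. Their values $|h|$ for different levels are far apart. At those of level $j$ we have
\[
d\log h=(k_j+o(1))\,d\log\rho .
\]
In particular they are not critical if $k_j>0$.

Suppose that all polar points of $\Omega(c)\setminus M_t$ over $\partial\bD$ have $k_j>0$. (If $e=1$ there are none.) The zeros of $dh$ in $\Omega(c)\setminus M_t$ are then isolated, since a curve of zeros would reach $\partial\bD$. So $\Omega(c)$ is obtained from $M_t$ by attaching $2$-cells, at least one for each zero. By \eqref{eq:runge} there are no such cells. Hence
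\begin{equation}\label{eq:below}
\Omega(c)\setminus M_t\text{ has no critical point, and }\Omega(c)\text{ retracts onto }M_t .
\end{equation}
It thus suffices to prove that every $k_j$ is positive. Otherwise let $j$ be the first index with $k_j\le0$. Put $p=p_j$ and $\gamma=\gamma_jt^{-a_j}$, and let $\ell$ be a prime dividing $p$.

\smallskip\noindent\emph{The case $k_j<0$.}
Let $c=|\gamma|(\sqrt2R)^{k_j}$, and let $\Omega'(c)$ be the analogue of $\Omega(c)$ for the radius $2R$. Let $T$ be its part over the annulus $R\le|\rho|\le2R$, and $T_1,T_2$ its parts over the inner and outer circles. The polar points of level $j$ have $|h|>c$ on the inner circle and $|h|<c$ on the outer one. So $T_1$ and $T_2$ are solid tori, whose meridian discs are the clusters of levels $j-1$ and $j$ respectively. Hence $T_1$ winds around the annulus $p$ times as often as $T_2$.

Since $k_j<0$, there is a vector field on $T$ which increases $|\rho|$, and decreases $|h|$ along $\{|h|=c\}$. So $T$ retracts onto $T_2$, and $H_1(T_1)\to H_1(T)$ is multiplication by $p$. By excision,
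\[
H_2(\Omega'(c),\Omega(c);\F_\ell)=H_2(T,T_1;\F_\ell)\ne0 .
\]
As \eqref{eq:below} applies to $\Omega(c)$, this contradicts \eqref{eq:runge} for the radius $2R$.

\smallskip\noindent\emph{The case $k_j=0$.}
Now all polar values of level $j$ are close to $\gamma$. For a small general $\varepsilon$, larger than the error in \eqref{eq:cluster}, put
\[
U=\Omega_t\cap\{|h-\gamma|\le\varepsilon|\gamma|\},\qquad C=\Omega_t\cap\{h=(1+\varepsilon)\gamma\}\subset\partial U .
\]
Over the annulus $|\gamma|/2\le|h|\le2|\gamma|$, the map $h$ is a fibration outside the disc $h(U)$ and finitely many points. So $H_2(U,C;\F)$ is a direct summand of $H_2(\Omega(2|\gamma|),\Omega(|\gamma|/2);\F)$, which vanishes by \eqref{eq:below} and \eqref{eq:runge}. Thus $H_2(U;\F)=0$ and $H_1(C;\F)\to H_1(U;\F)$ is injective, for every field $\F$. It follows that $H_1(U;\Z)$ is torsion free and $H^2(U;\Z)=0$. By duality, $H_1(\partial U;\Z)$ injects into $H_1(U;\Z)$.

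The part of $U$ over $\partial\bD$ contains a solid torus $T$ around $z=0$. Let $\kappa$ be the class of its core circle. The curve $C$ meets each meridian disc of $T$ in $p$ points, and the monodromy permutes them cyclically. So $\beta=C\cap T$ is a single simple closed curve on $\partial T$, homologous to $p\kappa$.

The class of $\beta$ vanishes in $H_1(U;\F_\ell)$, hence in $H_1(C;\F_\ell)$. So $\beta$ is the whole boundary of a component of $C$. Then $p\kappa=0$ in $H_1(U;\Z)$, hence $\kappa=0$ there and in $H_1(\partial U;\Z)$. Some longitude of $T$ therefore bounds in $\partial U\setminus\Int T$. So does $\beta$, and the two curves must have intersection number zero on $\partial T$. This makes $\beta$ equal to $p$ times a longitude in $H_1(\partial T)$, which is impossible for a simple closed curve. Step 1 is complete.

\medskip\noindent\textbf{Step 2.}
Assume now that $X_t$ is not of type A. We compare the two ends of $\overline W_t$ in finite covers.

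For a compact normal crossing curve $D$ on a smooth surface, let $\sigma(D)$ be the signature of its intersection matrix and $n(D)$ its number of nodes. The sum $\iota(D)=\sigma(D)+n(D)$ is unchanged by blow-ups. A finite quotient $G$ of $\pi$ defines branched covers of neighbourhoods of the boundaries of $X_0$ and $X_t$. Let $\widetilde D_0$ and $\widetilde D_t$ be the preimages of these boundaries in log resolutions of the covers.

\begin{lemma}\label{l:iota}
$\iota(\widetilde D_0)=\iota(\widetilde D_t)$.
\end{lemma}

\begin{proof}
Remove the interiors of the $M_t$ from the semistable family \eqref{eq:ss}. In what remains, the complement of $\cD\cup V_0$ is a bundle over $\Delta^*$ with fibre $W_t$, so it has the homotopy type of $\partial M\times\Delta^*$. Thus $G$ defines a finite cover, branched only along $\cD\cup E$. Apply semistable reduction to this cover, and keep the letters $S,E_i,\cD,V_t$ for the result. The $E_i$ are projective. Let $\tau$ be the number of triple points of $V_0$.

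Let $\psi$ be the nearby cycle complex of the constant sheaf on the complement of $\cD$, extended by zero. Its cohomology over the compact set $Q=E\cup(\cD\cap V_0)$ is the cohomology with compact supports of the cover of $W_t$. This vanishes, since $\overline W_t$ is an $h$-cobordism.

This cohomology carries a mixed Hodge structure, and its genus $\chi_1=\sum(-1)^{k+q}\dim\mathrm{Gr}_F^qH^k$ is additive over the strata of $Q$ \cite[Chapters 11, 14]{PS}. On a stratum outside $\cD$ which lies on $r$ components of $V_0$, the cohomology sheaves of $\psi$ are the exterior powers of $\Q(-1)^{r-1}$. So this stratum is counted with weight $2^{r-1}$. Now $\chi_1$ is the signature for a smooth projective surface, $0$ for a smooth projective curve, and $1$ for a point. Inclusion--exclusion gives
\begin{equation}\label{eq:hodge}
0=\sum_i\sigma(E_i)+\tau+n(\widetilde D_t)-n(\widetilde D_0).
\end{equation}

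Next, let $M'$ be a compact oriented $4$-manifold bounded by the cover of $\partial M$, and glue in $M'\times\Delta$. In the resulting $6$-manifold, $V_t$, $S$ and the $E_i$ are closed submanifolds, with $[V_t]=[S]+\sum[E_i]$. Each such submanifold $Z$ satisfies $3\sigma(Z)=p_1\cdot Z-Z^3$ by the signature theorem. The triple point formula gives $S^3+\sum E_i^3=3\tau$. Hence
\[
\sigma(V_t)-\sigma(S)=\sum_i\sigma(E_i)+\tau .
\]
By Novikov additivity the left side is $\sigma(\widetilde D_t)-\sigma(\widetilde D_0)$. Comparing with \eqref{eq:hodge} proves the lemma.
\end{proof}

Suppose that $X_0$ is of type A. It has a completion whose boundary consists of a section, full smooth fibres, and negative definite trees in other fibres. By plumbing calculus \cite{Ne}, $\pi$ is the free product of the fundamental group of the affine base curve and the local groups of the trees.

On the other hand, the link of $X_t$ is aspherical or has a finite non-abelian group. So $\pi$ is freely indecomposable and not cyclic. The base is therefore $\C$, and exactly one tree $T$ has a nontrivial group. The other trees contract to smooth points, by Mumford's theorem. Up to orientation, the link of $X_0$ is then the link of the singularity obtained by contracting $T$. The meridian $\mu$ of the fibre at infinity is, up to sign, a meridian of a component of $T$.

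By elementary transformations on the fibre at infinity, make the section a $(-1)$-curve, and contract it. That fibre becomes a rational curve of square $1$ meeting the rest of the boundary once. In the cover defined by $G$, its preimage consists of $[G:\langle\mu\rangle]$ disjoint curves of positive square. As $\widetilde D_0$ is connected, it has at most $n(\widetilde D_0)+1$ components. Hence
\[
\iota(\widetilde D_0)\ge2[G:\langle\mu\rangle]-1 .
\]

For $X_t$ take a completion of type P, or a dlt completion with $L$ nef on the boundary. Let $A_1,\dots,A_s\subset\pi$ be the groups, isomorphic to $\Z^2$, of the tori around its nodes. In the normalized cover the boundary has $\nu=\sum_j[G:\im A_j]$ nodes and at most $\nu+1$ components. Resolving the cyclic quotient singularities of this cover raises $n$ as much as it lowers $\sigma$. So $\iota(\widetilde D_t)\le2\nu+1$. Lemma \ref{l:iota} now gives, for every finite quotient $G$ of $\pi$,
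\begin{equation}\label{eq:index}
[G:\langle\mu\rangle]\le1+\sum_{j=1}^s[G:\im A_j].
\end{equation}

If $s=0$, all finite quotients of $\pi$ are cyclic. This is absurd, because $\pi$ is finitely generated, residually finite and not cyclic.

Let $s>0$. The two links are Haken, and we identify them by Waldhausen's theorem. In an aspherical singularity link, a meridian has a nonzero power which is conjugate into a JSJ torus, or into a regular fibre of a JSJ piece \cite{Ne}. Our $s$ tori include the JSJ tori. If there are no JSJ tori, ours are vertical, because the Euler number of a Seifert singularity link is nonzero. So some power $\mu^a$ with $a\ge1$ is conjugate into one of the $A_j$.

By Hempel's construction (\cite{He}, see also \cite[\S4]{FFM}), for arbitrarily large $q$ the Seifert pieces have finite covers inducing the subgroup $qA_j$ on every boundary torus, and these covers can be glued. Passing to the normal core, we get a finite quotient $G$ in which each $A_j$ has image $(\Z/q)^2$. Then $\mu$ has order at most $aq$, and \eqref{eq:index} gives $1/(aq)\le(1+s)/q^2$. This is false for large $q$.

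Therefore $X_0$ is of type P. Then $\pi$ is finite, so $X_t$ is not ordinary by Lemma \ref{l:surf}, and is of type P too.

\medskip\noindent\textbf{Step 3.}
The two links are now $S^3/G$ for one and the same $G\subset U(2)$, since non-abelian finite subgroups of $U(2)$ acting freely on $S^3$ are conjugate as soon as they are isomorphic (see the list in \cite{Br}). We use the following two results.

\begin{theorem}[\cite{KS}]
A $4$-dimensional $h$-cobordism between orientable spherical $3$-manifolds has zero Whitehead torsion.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{Ch}}]
Give $S^3/G$ the contact structure induced by the complex tangencies of $S^3\subset\C^2$. A symplectic $s$-cobordism from $S^3/G$ to itself is diffeomorphic to a product.
\end{theorem}

In a completion of type P, the divisor $D$ is ample. Choose a positively curved orbifold metric on $\cO(D)$, and let $\varphi=\|s_D\|^{-2}$, where $s_D$ is the canonical section. This is a strictly plurisubharmonic exhaustion whose high sublevel sets are cores. The contact structures of its high levels converge to the connection of the unit conormal bundle of $D$. By Gray's theorem they are isomorphic to the above structure on $S^3/G$. Let $\varphi_0$ and $\varphi_t$ be these functions on $X_0$ and $X_t$, and take $M=\{\varphi_0\le c\}$ with $c$ large.

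Extend $\varphi_0$ smoothly to $\cX$. Choose $\varepsilon$ and $k$ so that $\eta=\varepsilon(1+\|x\|^2)^k$ is smaller than $\varphi_0$ on $M$, and larger than $\varphi_0$ on some large sphere of $X_0$. For small $t$, take the regularized maximum of $\varphi_0$ and $\eta$ on $X_t$ inside this sphere, and $\eta$ outside. Then take the regularized maximum with $\varepsilon'\varphi_t^{k'}$, for $k'$ large and $\varepsilon'$ small.

We obtain a strictly plurisubharmonic exhaustion $\Phi$ of $X_t$. It has $M_t$ as a sublevel set, it is $C^\infty$ close to $\varphi_0$ near $M_t$, and it is a function of $\varphi_t$ near infinity. With the form $dd^c\Phi$, the $h$-cobordism between $\partial M_t$ and a high level of $\Phi$ is a symplectic cobordism from $S^3/G$ to itself. By the two theorems it is a product. So $M_t$ is a core, and Proposition \ref{p:core} applies. This proves Theorem \ref{t:hcob}, and with it Theorem \ref{t:main}. \qed

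\section{Some consequences}

We keep $f$ and $\lambda$ as in Theorem \ref{t:main}. The first consequence was obtained by Nguyen \cite{Ng} for maps $\C^{n+1}\to\C^n$.

\begin{corollary}
If $f$ is topologically trivial near $\lambda$, then it is $C^\infty$ trivial near $\lambda$.
\end{corollary}

\begin{proof}
Combine Proposition \ref{p:homotopy} with Theorem \ref{t:hcob}.
\end{proof}

\begin{corollary}
Let $d\ne2$. The following are equivalent:
\begin{enumerate}
\item $\lambda\notin B(f)$;
\item $f$ is a Serre fibration near $\lambda$;
\item $M_t\subset F_t$ is a homotopy equivalence for all $t$ near $\lambda$.
\end{enumerate}
In particular, $\lambda\notin B(f)$ if the fibres near $\lambda$ are contractible.
\end{corollary}

\begin{proof}
Clearly (1) implies (2). Under (2), the inclusion of each fibre into the preimage of a small ball is a homotopy equivalence, and (3) follows. Assume (3). Then (a) holds, and so does (b) if $d=1$. If $d\ge3$, then $\pi_1(\partial M_t)=\pi_1(M_t)$ on each component, hence $\pi_1(W_t)=\pi_1(F_t)$. Excision in the universal cover gives (b).
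\end{proof}

The example of \S\ref{s:example} shows that (3) does not imply (1) when $d=2$.

Finally, Gurjar's question has a negative answer for surfaces by the example in \cite{JT2}, whose fibres $\C\times(\C\setminus\{\pm1\})$ are of type A. Theorem \ref{t:ord} shows that every such example has a special fibre with $\bar\kappa=-\infty$.

\begin{corollary}
Let $d=2$ and $\bar\kappa(F_\lambda)\ge0$. If the fibres near $\lambda$ are connected and homeomorphic, then $\lambda\notin B(f)$. \qed
\end{corollary}

\end{document}
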